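\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[linktocpage=true,colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\CH}{\mathbb{C}\mathrm{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\Z}{\mathcal{Z}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The isoperimetric problem for complex subvarieties]{The isoperimetric problem for complex subvarieties of the complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}
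\keywords{isoperimetric inequality, complex hyperbolic space, complex subvariety, Liouville vector field}
\subjclass[2020]{53C42, 49Q15, 53C38, 32C30}

\begin{abstract}
In this article, we solve the isoperimetric problem for complex subvarieties of the complex hyperbolic space $\CH^N$ in all dimensions and codimensions. A domain in an $n$-dimensional subvariety has at least the perimeter of the geodesic ball of the same volume in $\CH^n$, and equality holds only for totally geodesic balls. We obtain this from a sharp inequality between the mass of an arbitrary $(2n-1)$-cycle and the symplectic volume it encloses. The proof uses deformations along a Liouville vector field which preserve this volume in any codimension. As an application, sharp contractive inequalities for weighted Bergman norms are established on complex submanifolds of the ball.
\end{abstract}

\maketitle
\tableofcontents

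\section{Introduction}

A basic question about the isoperimetric inequality is whether it passes, with its sharp constant, from a model space to its minimal submanifolds. Almgren \cite{Almgren} proved that this is so for area minimizing submanifolds of Euclidean space in any codimension, and Brendle \cite{Brendle} treated all minimal submanifolds of codimension at most two. In the real hyperbolic space, Choe and Gulliver \cite{ChoeGulliver} obtained the sharp inequality for minimal surfaces with radially connected boundary. Recently Almgren's inequality was extended, with the Euclidean constant, to CAT(0) spaces \cite{OpenAI1}. See \cite{CGW,OpenAI2} for the related work on the Cartan--Hadamard conjecture.

In all of these results the model has constant curvature. For the complex hyperbolic space, even the problem in codimension zero, raised by Gromov \cite{Gromov} and Ros \cite{Ros}, remained open for a long time. Silini \cite{Silini} solved it in a class of Hopf-symmetric sets, and Kalaj \cite{Kalaj} has now proved that the isoperimetric regions of every rank one symmetric space of noncompact type are geodesic balls.

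In this paper, we consider the problem in arbitrary codimension. Let $(\CH^N,g,\omega)$ be the complex hyperbolic space of holomorphic sectional curvature $-4$. Its complex subvarieties are area minimizing, and the question is whether those of dimension $n$ satisfy the isoperimetric inequality of $\CH^n$. To our knowledge this was open for all $2\leq n<N$.

Denote by $b_d$ the volume of the unit ball in $\mathbb{R}^d$. A geodesic ball of radius $r$ in $\CH^n$ has volume $b_{2n}\sinh^{2n}r$ and perimeter $2nb_{2n}\sinh^{2n-1}r\cosh r$. Thus the ball of volume $v$ has perimeter
\begin{align}\label{profile}
I(v)=2n\left(b_{2n}^{1/n}\,v^{2-\frac1n}+v^2\right)^{\frac12}.
\end{align}
We shall work with all cycles, and not only with boundaries of complex varieties. Let $\Z$ be the group of integral $(2n-1)$-cycles with compact support in $\CH^N$, and let $\M$ be the mass. The \emph{symplectic volume} enclosed by $\Gamma\in\Z$ is
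\[
V(\Gamma)=\int_Q\frac{\omega^n}{n!},
\]
where $Q$ is any compactly supported integral current with $\partial Q=\Gamma$. Since $\omega^n$ is exact, the choice of $Q$ does not matter. Our main result is the following.

\begin{theorem}\label{thm-cycles}
Let $1\leq n\leq N$. Every $\Gamma\in\Z$ satisfies
\begin{align}\label{main}
\M(\Gamma)\geq I(|V(\Gamma)|).
\end{align}
If $\Gamma\neq0$, equality holds if and only if $\Gamma$ is a geodesic sphere of a totally geodesic $\CH^n\subset\CH^N$, taken with multiplicity one and either orientation.
\end{theorem}

Next, let $Y$ be a complex subvariety of pure dimension $n$ of an open subset of $\CH^N$, and let $D\subset Y$ be a Borel set with compact closure in $Y$. Write $[D]$ for its current of integration and put $\Area(\partial D)=\M(\partial[D])$. For a smooth domain in the regular part of $Y$, this is the usual area of the boundary.

\begin{theorem}\label{thm-varieties}
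Let $Y$ and $D$ be as above, with $\Vol(D)>0$. Then
\begin{align}\label{isoineq}
\Area(\partial D)\geq \Area(\partial B),
\end{align}
where $B$ is a geodesic ball of $\CH^n$ with $\Vol(B)=\Vol(D)$. Equality holds if and only if, up to a null set, $D$ is a geodesic ball of a totally geodesic $\CH^n\subset\CH^N$.
\end{theorem}

\begin{remark}
\leavevmode
\begin{itemize}
\item[(1)] There is no assumption on the topology or the singularities of $Y$, and $\partial D$ may be disconnected. By pushing currents forward, one sees that (\ref{isoineq}) also holds for compact smooth domains in any K\"ahler manifold which admits a holomorphic isometric immersion into some $\CH^N$. Such a manifold need not be simply connected and may have some positive sectional curvatures.
\item[(2)] Each of the two terms in (\ref{profile}) was known to give a lower bound by itself. The first is the Euclidean bound, which for $n\geq2$ follows from \cite{OpenAI1}. The second is the linear bound $\Area(\partial D)\geq2n\Vol(D)$, which comes from a bounded primitive of $\omega^n$ as in \cite{GromovKahler}. Neither is sharp at any finite positive volume.
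\item[(3)] For $N=n$ we recover the complex case of Kalaj's theorem. The case $n=1$ is elementary and is included for completeness.
\end{itemize}
\end{remark}

Let us describe the proof. Every point of $\CH^N$ is the center of a radial vector field $X$ which is conformal for the K\"ahler form, $L_X\omega=2\omega$. We move a minimizing cycle along $X$ for a time which depends on the direction. These radial--angular stretches, their logarithmic volume correction, and the idea of summing the second variations over the coordinate functions of the direction sphere are due to Kalaj \cite{Kalaj} in codimension zero.

Our first observation is that the stretches act by multiplication on a primitive of \emph{each} power $\omega^n$. They can therefore be made to preserve $V$ in any codimension, although they do not preserve complex varieties. Three further points are needed. The measure to be balanced is now signed and depends on the center, so we find the center by a degree argument in the manner of Hersch \cite{Hersch}. The second variation must have a sign on all real $(2n-1)$-planes, which is the content of Proposition \ref{trace}. Finally, its vanishing no longer identifies the cycle. It does show that the Hopf vector field is tangent to the cycle, and this allows us to conclude with Almgren's Euclidean inequality in symplectic coordinates.

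Theorem \ref{thm-varieties} has a consequence in function theory. Regard $\CH^N$ as the unit ball $\mathbb{B}^N\subset\mathbb{C}^N$ with coordinate $w$. For $\alpha>n$ set
\[
c_\alpha=\int_{\CH^n}(1-|w|^2)^\alpha\,d\Vol=\frac{\pi^n}{(\alpha-1)(\alpha-2)\cdots(\alpha-n)}.
\]

\begin{theorem}\label{thm-bergman}
Let $Y$ be a closed $n$-dimensional complex submanifold of $\mathbb{B}^N$, with the volume induced by $g$, and let $f$ be a bounded holomorphic function on $Y$. Then for $p>0$, $\alpha>n$ and $q\geq1$,
\begin{align}\label{bergman}
\frac1{c_{q\alpha}}\int_Y|f|^{qp}(1-|w|^2)^{q\alpha}\,d\Vol\leq\left(\frac1{c_\alpha}\int_Y|f|^p(1-|w|^2)^\alpha\,d\Vol\right)^q.
\end{align}
Equality holds for $Y=\mathbb{B}^n$ and $f=1$.
\end{theorem}

\begin{remark}
For the unit disc this is a theorem of Kulikov \cite{Kulikov}, whose argument we follow. For $Y=\mathbb{B}^N$ see \cite{Kalaj} and the references there.
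\end{remark}

These results suggest an intrinsic statement, which we are not able to prove.

\medskip
\textbf{Conjecture.} The inequality (\ref{main}) holds in every complete simply connected K\"ahler manifold whose sectional curvature satisfies $K(e,e')\leq-1-3\langle Je,e'\rangle^2$ for all orthonormal pairs $e,e'$.
\medskip

The paper is arranged in the following way. In \S\ref{sec-prelim}, we introduce the Liouville vector fields and choose a center for a given cycle. In \S\ref{sec-deform}, we define the volume preserving deformation and compute the variation of the area element. In \S\ref{sec-rigidity}, we prove the inequality, with its equality case, for locally minimizing cycles. In \S\ref{sec-cycles}, we reduce Theorem \ref{thm-cycles} to that case. In \S\ref{sec-varieties}, we turn to complex subvarieties and prove Theorems \ref{thm-varieties} and \ref{thm-bergman}.

\section{The complex hyperbolic space and its Liouville vector fields}\label{sec-prelim}

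\subsection{Preliminaries}
Throughout the paper we put $k=2n-1$. Fix $o\in\CH^N$ and use the ball model with $o$ at the origin, so that $|w|=\tanh r$, where $r$ is the distance from $o$. The map
\[
z=\frac{w}{\sqrt{1-|w|^2}}=\rho\theta,\qquad \rho=\sinh r,\quad\theta\in S^{2N-1},
\]
is a diffeomorphism onto $\mathbb{C}^N$. We call $z$ the \emph{symplectic coordinates} centered at $o$. Let $\eta=\langle i\theta,d\theta\rangle$ be the contact form of $S^{2N-1}$, and write the round metric as $g_H+\eta^2$. The polar form of the complex hyperbolic metric is
\begin{align}\label{metric}
g=\frac{d\rho^2}{1+\rho^2}+\rho^2(1+\rho^2)\eta^2+\rho^2g_H,\qquad \omega=d\Big(\frac{\rho^2}{2}\eta\Big).
\end{align}
Thus $\omega$ is also the K\"ahler form of the Euclidean metric
\begin{align}\label{euclid}
g_E=d\rho^2+\rho^2\eta^2+\rho^2g_H.
\end{align}
Complex linear subspaces in the coordinates $z$ are totally geodesic for $g$.

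Away from $o$ we have the $g$-unit vector fields $\N=\partial_r$ and $\xi=J\N$, whose dual $1$-forms are
\[
e^0=\frac{d\rho}{\sqrt{1+\rho^2}},\qquad e^1=\rho\sqrt{1+\rho^2}\,\eta.
\]
The \emph{Liouville vector field} centered at $o$ is
\[
X=\rho\partial_\rho=\tanh r\,\N.
\]
It is smooth, and $L_X\omega=2\omega$ by (\ref{metric}).

We use the standard theory of integral currents \cite{Federer}: compactness, slicing, the area formula, boundary rectifiability and the constancy theorem. We write $\|\Gamma\|$ for the mass measure of $\Gamma$ and $\vec\Gamma$ for its orienting unit $k$-vector. A subscript $E$ refers to the metric $g_E$. Wirtinger's inequality says that $|\omega^n/n!|\leq1$ on unit simple $2n$-vectors, with equality exactly on complex planes. It holds for both $g$ and $g_E$. We also need the following result.

\begin{theorem}[Almgren \cite{Almgren}]\label{almgren}
Let $\Gamma\neq0$ be an integral $k$-cycle with compact support in Euclidean space, and let $Q$ be an integral current of least mass with $\partial Q=\Gamma$. Then
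\[
\M_E(\Gamma)\geq(k+1)\,b_{k+1}^{\frac1{k+1}}\,\M_E(Q)^{\frac{k}{k+1}},
\]
with equality only if $Q$ is a flat round ball of multiplicity one.
\end{theorem}

\subsection{The symplectic volume}
Define the smooth $k$-form
\begin{align}\label{beta}
\beta_o=\frac1{2n}\,\iota_X\frac{\omega^n}{n!}=\frac{\rho^{2n}}{2^n\,n!}\,\eta\wedge(d\eta)^{n-1}.
\end{align}
Since $L_X\omega^n=2n\,\omega^n$, we have $d\beta_o=\omega^n/n!$. By Wirtinger's inequality, the comass of $\beta_o$ in the two metrics satisfies
\begin{align}\label{comass}
\|\beta_o\|\leq\frac{\tanh r}{2n},\qquad \|\beta_o\|_E\leq\frac{\rho}{2n}.
\end{align}
For $\Gamma\in\Z$, consider the signed measure $\mu_o=\beta_o(\vec\Gamma)\,\|\Gamma\|$. By Stokes' formula,
\begin{align}\label{volume}
V(\Gamma)=\Gamma(\beta_o)=\int d\mu_o\qquad\text{for every }o\in\CH^N.
\end{align}
In particular, $V$ is additive, continuous under weak convergence in a fixed compact set, and invariant under holomorphic isometries.

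\begin{lemma}\label{center}
Let $\Gamma\in\Z$ with $V(\Gamma)\neq0$. There is a point $o$ such that, in the symplectic coordinates centered at $o$,
\begin{align}\label{balance}
\int\theta_j\,d\mu_o=0,\qquad j=1,\dots,2N,
\end{align}
where $\theta_1,\dots,\theta_{2N}$ are the real coordinates of $\theta$.
\end{lemma}

\begin{proof}
For $x\neq o$, the direction $\theta$ is identified with the unit vector $\theta_o(x)=\exp_o^{-1}(x)/d(o,x)$ of $T_o\CH^N$. Define a vector field on $\CH^N$ by
\[
W(o)=\frac1{V(\Gamma)}\int\theta_o(x)\,d\mu_o(x).
\]
By (\ref{comass}) the form $\beta_o$ vanishes at $o$, so $\theta_o\beta_o$ depends continuously on $(o,x)$. Hence $W$ is continuous.

Suppose that $\spt\Gamma\subset B_\delta(p)$ and $d(o,p)=L>\delta$. The curvature is negative, so $\exp_o^{-1}$ is $1$-Lipschitz, and $|\theta_o(x)-\theta_o(p)|\leq2\delta/L$ on $\spt\Gamma$. The total variation of $\mu_o$ is at most $\M(\Gamma)/(2n)$. Using (\ref{volume}), we obtain
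\[
\langle W(o),\theta_o(p)\rangle\geq1-\frac{\delta\,\M(\Gamma)}{nL|V(\Gamma)|}.
\]
For large $L$, the field $W$ therefore points strictly inward along $\partial B_L(p)$. By Brouwer's theorem it has a zero in $B_L(p)$.
\end{proof}

\section{The volume preserving deformation}\label{sec-deform}

In this section the center $o$ is fixed. For a smooth function $\psi$ on $S^{2N-1}$, let
\[
\Phi_\psi(z)=e^{\psi(\theta)}z,\qquad\Phi_\psi(0)=0.
\]
This map follows the flow of $X$ for the time $\psi(\theta)$. It is a locally bi-Lipschitz homeomorphism and is smooth away from $o$. It fixes $\theta$ and multiplies $\rho$ by $e^\psi$. Since the last expression in (\ref{beta}) does not contain $d\rho$, we have
\[
\Phi_\psi^*\beta_o=e^{2n\psi}\beta_o .
\]
A point has $\|\Gamma\|$-measure zero, so for every $\Gamma\in\Z$,
\begin{align}\label{volchange}
V(\Phi_{\psi\#}\Gamma)=\int e^{2n\psi}\,d\mu_o.
\end{align}

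\begin{proposition}\label{preserve}
Assume that $V(\Gamma)\neq0$ and that (\ref{balance}) holds. For small $|t|$ put
\begin{align}\label{deformation}
a_j(t)=-\frac1{2n}\log\left(\frac1{V(\Gamma)}\int e^{2nt\theta_j}\,d\mu_o\right),\qquad \Gamma_j(t)=\big(\Phi_{t\theta_j+a_j(t)}\big)_\#\Gamma .
\end{align}
Then $V(\Gamma_j(t))=V(\Gamma)$, and
\begin{align}\label{aj}
a_j(0)=a_j'(0)=0,\qquad\sum_{j=1}^{2N}a_j''(0)=-2n.
\end{align}
\end{proposition}

\begin{proof}
The argument of the logarithm equals $1$ at $t=0$, so $a_j$ is smooth near $0$ and $a_j(0)=0$. The volume is preserved by (\ref{volchange}). From (\ref{balance}) we get $a_j'(0)=0$ and
\[
a_j''(0)=-\frac{2n}{V(\Gamma)}\int\theta_j^2\,d\mu_o.
\]
Now sum over $j$ and use (\ref{volume}).
\end{proof}

Next, we compute the change of the area element. Put
\[
s=\tanh^2r=\frac{\rho^2}{1+\rho^2},\qquad \lambda=\frac{1+e^{2\psi}\rho^2}{1+\rho^2}=1-s+se^{2\psi}.
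\]
By (\ref{metric}), $\Phi_\psi^*g=e^{2\psi}(g+h)$, where
\begin{align}\label{pullback}
h=\lambda^{-1}\big(e^0+\sqrt s\,d\psi\big)^2-(e^0)^2+(\lambda-1)(e^1)^2 .
\end{align}
Let $T$ be any real $k$-plane at a point other than $o$. The Jacobian of $\Phi_\psi$ on $T$ is
\begin{align}\label{jacobian}
\Jac_T(\psi)=e^{k\psi}\sqrt{\det(\mathrm{Id}+h|_T)}.
\end{align}
We denote by $\Jac_T'[\varphi]$ and $\Jac_T''[\varphi]$ the first two derivatives of $\Jac_T(t\varphi)$ at $t=0$. With $\top$ the orthogonal projection onto $T$, set
\[
\tau=|\N^\top|^2,\qquad\zeta=|\xi^\top|^2,\qquad\chi=\langle\N^\top,\xi^\top\rangle,\qquad\gamma=1-\zeta,\qquad G=\begin{pmatrix}\tau&\chi\\ \chi&\zeta\end{pmatrix}.
\]
Since $\N$ and $\xi$ are orthonormal, $0\leq G\leq\mathrm{Id}$.

\begin{proposition}[Variation formulas]\label{variation}
For every $k$-plane $T$ we have
\begin{align}
\Jac_T'[1]&=k+s(\zeta-\tau),\label{first}\\
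\sum_{j=1}^{2N}\Jac_T''[\theta_j]&=\big(k+s(\zeta-\tau)\big)^2+2s\zeta+2s(2s-1)\tau-2s^2(\zeta^2+\tau^2-2\chi^2)\nonumber\\
&\quad+(1-s)(1-\tau)(k-\tau-s\zeta).\label{second}
\end{align}
\end{proposition}

\begin{proof}
Take $\psi=t\varphi$, and let a prime denote the derivative at $t=0$. Then
\[
\lambda'=2s\varphi,\qquad\lambda''=4s\varphi^2,\qquad(\lambda^{-1})'=-2s\varphi,\qquad(\lambda^{-1})''=4s(2s-1)\varphi^2.
\]
Put $v=\sqrt s\,(\nabla\varphi)^\top$ and $S=\N^\top\otimes v+v\otimes\N^\top$. Restricting (\ref{pullback}) to $T$, we find
\begin{align*}
h'&=2s\varphi\,(\xi^\top\otimes\xi^\top-\N^\top\otimes\N^\top)+S,\\
h''&=4s\varphi^2\,\xi^\top\otimes\xi^\top+4s(2s-1)\varphi^2\,\N^\top\otimes\N^\top+2v\otimes v-4s\varphi\,S.
\end{align*}
By (\ref{jacobian}),
\begin{align}
\Jac_T'[\varphi]&=k\varphi+\tfrac12\tr h'=\varphi\big(k+s(\zeta-\tau)\big)+\langle\N^\top,v\rangle,\label{var-eq1}\\
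\Jac_T''[\varphi]&=\Jac_T'[\varphi]^2+\tfrac12\tr h''-\tfrac12|h'|^2.\label{var-eq2}
\end{align}
The choice $\varphi=1$ in (\ref{var-eq1}) gives (\ref{first}).

Now take $\varphi=\theta_j$, and write $v_j$ and $h_j$ for the corresponding quantities. From $\sum_j\theta_j^2=1$ we get $\sum_j\theta_jv_j=0$, so all terms linear in $\theta_jv_j$ cancel in the sum. Moreover $\sum_jd\theta_j^2=g_H+\eta^2$, and hence by (\ref{metric}),
\begin{align}\label{var-eq3}
s\sum_jd\theta_j^2=(1-s)\big(g-(e^0)^2-s(e^1)^2\big).
\end{align}
Taking the trace on $T$ gives
\begin{align}\label{var-eq4}
\sum_j|v_j|^2=(1-s)(k-\tau-s\zeta).
\end{align}
The three terms of (\ref{var-eq2}) sum to
\begin{align*}
\sum_j\Jac_T'[\theta_j]^2&=\big(k+s(\zeta-\tau)\big)^2+\sum_j\langle\N^\top,v_j\rangle^2,\\
\frac12\sum_j\tr h_j''&=2s\zeta+2s(2s-1)\tau+\sum_j|v_j|^2,\\
\frac12\sum_j|h_j'|^2&=2s^2(\zeta^2+\tau^2-2\chi^2)+\tau\sum_j|v_j|^2+\sum_j\langle\N^\top,v_j\rangle^2.
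\end{align*}
Together with (\ref{var-eq4}), these give (\ref{second}).
\end{proof}

In view of (\ref{aj}), the quantity which matters is
\[
\mathcal{T}(T)=\sum_{j=1}^{2N}\Jac_T''[\theta_j]-2n\,\Jac_T'[1].
\]
For real hyperplanes it was computed in \cite{Kalaj}. We now show that it has a sign in every codimension.

\begin{proposition}\label{trace}
For every $k$-plane $T$,
\begin{align}\label{trace-eq}
-\mathcal{T}(T)&=(k-3s^2)\tau+s(k-3s)\gamma+s^2(\tau+\gamma)^2+(1-s)\tau(1-\tau+s\gamma)\nonumber\\
&\quad+2s^2\big(\det G+\det(\mathrm{Id}-G)\big).
\end{align}
Consequently, if $n\geq2$, then $\mathcal{T}(T)\leq0$, and equality implies $\N\perp T$ and $\xi\in T$.
\end{proposition}

\begin{proof}
Since $2n=k+1$, Proposition \ref{variation} gives
\begin{align*}
\mathcal{T}&=\big(k+s(\zeta-\tau)\big)\big(s(\zeta-\tau)-1\big)+2s\zeta+2s(2s-1)\tau-2s^2(\zeta^2+\tau^2-2\chi^2)\\
&\quad+(1-s)(1-\tau)(k-\tau-s\zeta)\\
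&=-k(\tau+s\gamma)-s^2(\zeta+\tau)^2+s(\zeta-\tau)+4s^2\tau+4s^2\chi^2-(1-s)(1-\tau)(\tau+s\zeta).
\end{align*}
Substituting $\zeta=1-\gamma$, we get
\begin{align}\label{trace-eq1}
\mathcal{T}=-k(\tau+s\gamma)+s^2(\tau+\gamma)-s^2(\tau-\gamma)^2+4s^2\chi^2-(1-s)\tau(1-\tau+s\gamma).
\end{align}
On the other hand,
\[
\det G+\det(\mathrm{Id}-G)=\tau+\gamma-2\tau\gamma-2\chi^2 .
\]
Using this to eliminate $\chi^2$ from (\ref{trace-eq1}), we obtain (\ref{trace-eq}).

If $n\geq2$, then $k\geq3$. As $0<s<1$ and $0\leq G\leq\mathrm{Id}$, every term on the right of (\ref{trace-eq}) is nonnegative, and the coefficients $k-3s^2$ and $s(k-3s)$ are positive. Hence $\mathcal{T}=0$ forces $\tau=\gamma=0$.
\end{proof}

\section{Rigidity theorem for minimizing cycles}\label{sec-rigidity}

We say that $\Gamma\in\Z$ is \emph{locally minimizing} if there is an open set $U\supset\spt\Gamma$ such that $\M(\Gamma)\leq\M(\Gamma')$ for all $\Gamma'\in\Z$ supported in $U$ with $V(\Gamma')=V(\Gamma)$. No regularity theory for such cycles will be used.

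\begin{proposition}\label{hopf}
Let $n\geq2$, let $\Gamma$ be locally minimizing with $V(\Gamma)\neq0$, and let $o$ be given by Lemma \ref{center}. Then $\|\Gamma\|$-almost every tangent plane of $\Gamma$ is orthogonal to $\N$ and contains $\xi$.
\end{proposition}

\begin{proof}
For small $|t|$, the cycles $\Gamma_j(t)$ in (\ref{deformation}) are supported in $U$ and enclose the same symplectic volume as $\Gamma$. Therefore the function
\[
A_j(t)=\M(\Gamma_j(t))=\int\Jac_{T_x\Gamma}\big(t\theta_j+a_j(t)\big)\,d\|\Gamma\|(x)
\]
has a local minimum at $t=0$.

By (\ref{pullback}) and (\ref{jacobian}), the integrand is a smooth function of $t$, $s$, $\theta_j$ and the restrictions of $e^0$, $e^1$, $\sqrt s\,d\theta_j$ to $T_x\Gamma$. These data are uniformly bounded, also near $o$, because $\sqrt s\,|d\theta_j|\leq1$ by (\ref{var-eq3}). So we may differentiate twice under the integral. Since $a_j(0)=a_j'(0)=0$,
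\[
A_j''(0)=\int\Big(\Jac_{T_x\Gamma}''[\theta_j]+a_j''(0)\,\Jac_{T_x\Gamma}'[1]\Big)\,d\|\Gamma\|(x).
\]
Summing over $j$ and using (\ref{aj}), we arrive at
\[
0\leq\sum_{j=1}^{2N}A_j''(0)=\int\mathcal{T}(T_x\Gamma)\,d\|\Gamma\|(x).
\]
The conclusion follows from Proposition \ref{trace}.
\end{proof}

We can now compare $\Gamma$ with the same cycle in the Euclidean metric.

\begin{theorem}\label{rigidity}
Let $n\geq2$ and let $\Gamma$ be locally minimizing with $v=|V(\Gamma)|>0$. Then $\M(\Gamma)\geq I(v)$. If equality holds, then $\Gamma$ is a geodesic sphere of a totally geodesic $\CH^n$, with multiplicity one.
\end{theorem}

\begin{proof}
Use the symplectic coordinates centered at the point $o$ of Proposition \ref{hopf}. Almost every tangent plane of $\Gamma$ has the form $\mathbb{R}\xi\oplus T'$ with $T'\subset\ker d\rho\cap\ker\eta$. By (\ref{metric}) and (\ref{euclid}), this splitting is orthogonal for both $g$ and $g_E$. The two metrics agree on $T'$, while $g=(1+\rho^2)g_E$ on $\mathbb{R}\xi$. Hence, by the triangle inequality in $\mathbb{R}^2$,
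\begin{align}\label{rig-eq1}
\M(\Gamma)=\int\sqrt{1+\rho^2}\,d\|\Gamma\|_E\geq\left(\M_E(\Gamma)^2+\Big(\int\rho\,d\|\Gamma\|_E\Big)^2\right)^{\frac12}.
\end{align}
From (\ref{comass}) and (\ref{volume}) we have
\begin{align}\label{rig-eq2}
\int\rho\,d\|\Gamma\|_E\geq2nv.
\end{align}
Let $Q$ be a filling of $\Gamma$ with least Euclidean mass. Wirtinger's inequality for $g_E$ gives $\M_E(Q)\geq v$, and then Theorem \ref{almgren} yields
\begin{align}\label{rig-eq3}
\M_E(\Gamma)\geq2n\,b_{2n}^{\frac1{2n}}\,\M_E(Q)^{1-\frac1{2n}}\geq2n\,b_{2n}^{\frac1{2n}}\,v^{1-\frac1{2n}}.
\end{align}
Inserting (\ref{rig-eq2}) and (\ref{rig-eq3}) in (\ref{rig-eq1}), we obtain $\M(\Gamma)\geq I(v)$.

Suppose that equality holds. Then (\ref{rig-eq3}) shows that $Q$ is a round ball of multiplicity one in an affine complex $n$-plane. Let $\rho_0$ be its radius, so that $2nv=\rho_0\M_E(\Gamma)$. Equality in (\ref{rig-eq1}) means that $\rho$ is constant on $\spt\Gamma$, and equality in (\ref{rig-eq2}) shows that the constant is $\rho_0$. A round sphere of radius $\rho_0$ inside $\{|z|=\rho_0\}$ is a great sphere. Thus $Q$ is centered at $o$ and lies in a complex linear subspace, which is a totally geodesic $\CH^n$.
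\end{proof}

\section{The isoperimetric problem for cycles}\label{sec-cycles}

In this section we prove Theorem \ref{thm-cycles}. By (\ref{profile}), the function $I$ is increasing and $I(v)/v$ is strictly decreasing. In particular, $I$ is strictly subadditive.

Following Almgren's strategy \cite{Almgren}, we replace a counterexample by an extremal cycle. We minimize inside a large ball, and the next estimate allows us to move a piece of the minimizer away from the boundary of that ball.

\begin{lemma}\label{density}
Let $n\geq2$, let $K$ be a closed geodesic ball, and let $\Lambda>0$. Assume that $\Gamma\in\Z$ is supported in $K$ and that
\begin{align}\label{almostmin}
\M(\Gamma)\leq\M(\Gamma')+\Lambda|V(\Gamma)-V(\Gamma')|
\end{align}
for all $\Gamma'\in\Z$ supported in $K$. Then $\|\Gamma\|(B_1(o))\geq b_ke^{-\Lambda}$ for $\|\Gamma\|$-almost every $o$.
\end{lemma}

\begin{proof}
At $\|\Gamma\|$-almost every point the density of $\Gamma$ is at least one. Let $o$ be such a point, let $\Gamma_r$ be the restriction of $\Gamma$ to $B_r(o)$, and put $m(r)=\M(\Gamma_r)>0$. For almost every $r$, the current $\Gamma_r$ is integral and $\M(\partial\Gamma_r)\leq m'(r)$.

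Let $C_r$ be the geodesic cone over $\partial\Gamma_r$ with vertex $o$. Then $\partial C_r=\partial\Gamma_r$, and $C_r$ is supported in $K$ by convexity. The geodesic contraction toward $o$ with ratio $t\in[0,1]$ is $t$-Lipschitz, so
\[
\M(C_r)\leq\frac rk\,m'(r).
\]
Moreover $C_r(\beta_o)=0$, because $X$ is tangent to the cone and $\iota_X\beta_o=0$. For $\Gamma'=\Gamma-\Gamma_r+C_r$ we thus get from (\ref{comass})
\[
|V(\Gamma)-V(\Gamma')|=|\Gamma_r(\beta_o)|\leq\frac{r}{2n}\,m(r).
\]
Now (\ref{almostmin}) gives $m\leq\frac rkm'+\frac{\Lambda r}{2n}m$, and hence
\[
\frac{m'(r)}{m(r)}\geq\frac kr-\Lambda\qquad\text{for almost every }r.
\]
Since $m$ is nondecreasing, we may integrate to obtain $m(1)\geq e^{-\Lambda}\varepsilon^{-k}m(\varepsilon)$ for $0<\varepsilon<1$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proposition}\label{existence}
Let $n\geq2$. If (\ref{main}) fails for some cycle, then it fails for a locally minimizing cycle.
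\end{proposition}

\begin{proof}
Suppose that (\ref{main}) fails for $\Gamma_0$. After reversing the orientation if necessary, we have $v=V(\Gamma_0)>0$ and $\M(\Gamma_0)<I(v)$. Put
\[
\Lambda=\frac{I(v)}v,\qquad L=\frac{e^\Lambda I(v)}{b_k},
\]
and choose a closed geodesic ball $K\supset\spt\Gamma_0$ of radius greater than $6L+1$. By the compactness theorem, the functional
\[
\mathcal{F}(\Gamma)=\M(\Gamma)+\Lambda|V(\Gamma)-v|
\]
has a minimizer $\Gamma$ among the cycles of $\Z$ supported in $K$. It satisfies (\ref{almostmin}), and $\mathcal{F}(\Gamma)\leq\mathcal{F}(\Gamma_0)<I(v)$.

Observe that
\[
I(v)\leq I(|y|)+\Lambda|y-v|\qquad\text{for all }y\in\mathbb{R}.
\]
For $y\geq v$ this holds because $I$ is increasing, for $0\leq y\leq v$ because $I(y)\geq\Lambda y$, and for $y<0$ because $\Lambda v=I(v)$. Taking $y=V(\Gamma)$, we conclude that
\begin{align}\label{exist-eq1}
\M(\Gamma)<I(|V(\Gamma)|).
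\end{align}

Among the points for which the estimate of Lemma \ref{density} holds, choose a maximal family with mutual distances at least $2$. Since $\M(\Gamma)<I(v)$, the family has at most $L$ members. The closed balls of radius $2$ about them cover $\spt\Gamma$. Let $U_i$ be the connected components of the union of the concentric open balls of radius $3$. Each $U_i$ has diameter at most $6L$. Its characteristic function is locally constant near $\spt\Gamma$, so the restriction $\Gamma^i$ of $\Gamma$ to $U_i$ is a cycle.

We have $\M(\Gamma)=\sum_i\M(\Gamma^i)$ and $V(\Gamma)=\sum_iV(\Gamma^i)$. By (\ref{exist-eq1}) and the subadditivity of $I$, there is an index $i$ with
\[
\M(\Gamma^i)<I(|V(\Gamma^i)|).
\]
If $\Gamma'\in\Z$ is supported in $K$ and $V(\Gamma')=V(\Gamma^i)$, then comparing $\Gamma$ with $\Gamma-\Gamma^i+\Gamma'$ gives $\M(\Gamma^i)\leq\M(\Gamma')$.

Finally, move $\Gamma^i$ by a holomorphic isometry so that its support contains the center of $K$. Its mass and symplectic volume do not change, and its support now lies in the interior of $K$. The resulting cycle is locally minimizing and violates (\ref{main}).
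\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cycles}]
Geodesic spheres of a totally geodesic $\CH^n$ attain equality by the definition of $I$.

Let $n\geq2$. A cycle which violates (\ref{main}) has $V\neq0$, so Proposition \ref{existence} and Theorem \ref{rigidity} together prove the inequality. If $\Gamma\neq0$ attains equality, then $V(\Gamma)\neq0$, and $\Gamma$ is locally minimizing by the inequality just proved. Theorem \ref{rigidity} then identifies $\Gamma$.

Let $n=1$. An integral $1$-cycle is a countable sum of simple closed Lipschitz curves whose lengths add up to its mass \cite[4.2.25]{Federer}. As $I$ is strictly subadditive, it is enough to consider one such curve $c$, parametrized by arclength. Let $\ell$ be its length and $v=|V(c)|$. Choose $o$ on the curve, and let $2R$ be the maximum of $r$ along it. Since $r'=\langle c',\N\rangle$, the Cauchy--Schwarz inequality gives
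\begin{align}\label{curve}
\frac{\tanh r}{\tanh2R}\,|\langle c',\xi\rangle|+\Big(1-\frac{\tanh^2r}{\tanh^22R}\Big)^{\frac12}|r'|\leq1 .
\end{align}
Here $\beta_o=\frac12\tanh r\,e^1$, and $r$ goes from $0$ to $2R$ and back to $0$. Integrating (\ref{curve}), we find
\begin{align*}
\ell&\geq2v\coth2R+2\int_0^{2R}\Big(1-\frac{\tanh^2r}{\tanh^22R}\Big)^{\frac12}dr\\
&=v\coth R+(v+\pi)\tanh R\geq2\sqrt{v(v+\pi)}=I(v).
\end{align*}
If equality holds, then $c'$ lies in the span of $\N$ and $\xi$ almost everywhere. The projection of $c\setminus\{o\}$ to $\mathbb{C}\mathrm{P}^{N-1}$ is then constant, so $c$ lies in a totally geodesic $\CH^1$. By the equality case of the classical isoperimetric inequality in the hyperbolic plane, $c$ is a circle.
\end{proof}

\section{Complex subvarieties}\label{sec-varieties}

We now specialize to cycles which bound a piece of a complex subvariety. For them the symplectic volume is the Riemannian volume of that piece.

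\begin{proof}[Proof of Theorem \ref{thm-varieties}]
The current $[D]$ is rectifiable and has finite mass and compact support. We may assume that $\M(\partial[D])<\infty$. Then $\Gamma=\partial[D]$ belongs to $\Z$ by the boundary rectifiability theorem. The tangent planes of $Y$ are complex, so $V(\Gamma)=\Vol(D)$, and (\ref{isoineq}) follows from Theorem \ref{thm-cycles}.

Totally geodesic balls clearly attain equality. Conversely, suppose that equality holds. Then $\partial[D]=\partial[B]$ for a geodesic ball $B$ of a totally geodesic $\CH^n$. In the ball model centered at the center of $B$, this $\CH^n$ is cut out by a complex linear subspace $P$. Let $f_0$ be any complex linear function vanishing on $P$, and put
\[
f_j=w_jf_0\quad(1\leq j\leq N),\qquad\sigma=\frac i2\sum_{j=0}^Nf_j\,d\bar f_j.
\]
The form $\sigma$ vanishes at all points of $P$. Therefore
\[
0=\Gamma(\sigma\wedge\omega^{n-1})=\int_D\frac i2\sum_{j=0}^Ndf_j\wedge d\bar f_j\wedge\omega^{n-1}.
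\]
The integrand is a positive multiple of $\sum_j|df_j|_{TY}|^2$ times the volume form. So at almost every point of $D$ we have $df_0=0$ and $f_0\,dw_j=0$ on $TY$ for all $j$, and this forces $f_0=0$.

Hence $[D]$ is supported in $P$. Then $[D]-[B]$ is a compactly supported cycle of top dimension in $P$, and it vanishes by the constancy theorem.
\end{proof}

Finally, we apply the inequality to superlevel sets, as in \cite{Kulikov}.

\begin{proof}[Proof of Theorem \ref{thm-bergman}]
Put $u=|f|^p(1-|w|^2)^\alpha$ on $Y$. We may assume that $0<\int_Yu<\infty$, and after scaling $f$, that $\int_Yu=c_\alpha$. Since $f$ is bounded and $Y$ is closed, the set $\{u\geq t\}$ is compact for each $t>0$. Define $m(t)$ and $\varrho(t)\geq0$ by
\[
m(t)=\Vol\{u>t\}=b_{2n}\,\varrho(t)^{2n}.
\]
We have $\omega=-\frac i2\partial\bar\partial\log(1-|w|^2)$, and $\log|f|$ is pluriharmonic where $f\neq0$. Thus $\Delta_Y\log u=-4n\alpha$ on $\{u>0\}$. For every regular value $t\in(0,\max u)$, the divergence theorem and the coarea formula give
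\[
\int_{\{u=t\}}|\nabla u|=4n\alpha\,t\,m(t),\qquad\int_{\{u=t\}}\frac1{|\nabla u|}=-m'(t).
\]
By the Cauchy--Schwarz inequality and Theorem \ref{thm-varieties},
\[
-4n\alpha\,t\,m\,m'\geq I(m)^2=4n^2m^2(1+\varrho^{-2}).
\]
In view of Sard's theorem, this says that
\[
\frac{d}{dt}\log(1+\varrho^2)\leq-\frac1{\alpha t}\qquad\text{for almost every }t\in(0,\max u).
\]
The function $\log(1+\varrho^2)$ is nonincreasing, so we may integrate. It follows that
\[
F(t)=t\big(1+\varrho(t)^2\big)^\alpha
\]
is nonincreasing on $(0,\max u)$.

Let $m_0$ be the distribution function of $(1-|w|^2)^\alpha=(1+\rho^2)^{-\alpha}$ on $\CH^n$. For $t<\max u$ we have $m(t)>m_0(t)$ exactly when $F(t)>1$, and for $t\geq\max u$ we have $m(t)=0$. Hence there is $t_0\geq0$ such that $m\geq m_0$ on $(0,t_0)$ and $m\leq m_0$ on $(t_0,\infty)$. By our normalization, $\int_0^\infty(m-m_0)\,dt=0$. Therefore
\[
\int_Yu^q-c_{q\alpha}=q\int_0^\infty\big(t^{q-1}-t_0^{q-1}\big)\big(m(t)-m_0(t)\big)\,dt\leq0
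\]
for $q>1$. This is (\ref{bergman}), the case $q=1$ being trivial.
\end{proof}

\end{document}
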